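\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tPsi}{\widetilde{\Psi}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title[Rigidity of Local Factors and Multiplicativity]{On the Rigidity of Local Factors and Multiplicativity for Rankin--Selberg Integrals}
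\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an arbitrary Rankin--Selberg integral on a split group which unfolds to the Whittaker model, and whose local integrals converge and are not identically zero. We prove that it has a local functional equation at every place. When the $L$-function is of Langlands--Shahidi type, we prove that the resulting $\gamma$-factors are those of Shahidi, up to a value of the central character and a factor independent of the representation. In particular they are multiplicative. The only local computation needed is the unramified one. We apply this to the exterior cube integral for $GL_6$ and the spin integral for $GSp_6$.
\end{abstract}

\maketitle

\section*{Introduction}

An integral representation of an automorphic $L$-function normally comes with an Euler product and an unramified computation. At the remaining places one has to prove a local functional equation, show that its $\gamma$-factor is multiplicative under parabolic induction, and identify that factor with the one given by the Langlands--Shahidi method \cite{Sh90} when the latter applies. We refer to \cite{GS} for the two methods. These problems have so far been treated one integral at a time.

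For $GL_n\times GL_m$ they were solved by Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} and Shahidi \cite{Sh84}. For orthogonal and symplectic groups they were solved by Soudry \cite{So93,So95,So00} and Kaplan \cite{Ka}; see \cite{KLL,ACS} for general spin groups. In these works multiplicativity comes first, by a long calculation with the integral, and the comparison follows. Beuzart-Plessis \cite{BP} treated the Asai integral by globalization and analytic continuation, putting the uncontrolled ramification at a split place, where the integral is that of \cite{JPSS}. Other integrals have no such places. Thus the recent work of Jiang, Liu, Sun and Tian \cite{JLST} on the Jacquet--Shalika integral again rests on a calculation for principal series. For exceptional integrals such as those of \cite{BG,GR}, the $\gamma$-factors have to our knowledge not been determined.

In this paper we solve these problems simultaneously for the integrals on a split group $G$ over a number field $k$ which unfold to the Whittaker model, in the sense of Section 2. Apart from the global identity, we assume only that the local integrals $\Psi_v$ converge in a half plane and do not vanish identically. We show that they continue meromorphically and satisfy a functional equation $\tPsi_v=\Gamma_v(s,\pi)\Psi_v$, for every place $v$ and every irreducible generic representation $\pi$ (Theorem \ref{thm:FE}). If the unramified computation produces Langlands--Shahidi $L$-functions, with $\gamma$-factors $\gamma_v(s,\pi)$, we show that
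\begin{equation}\label{eq:intro}
\Gamma_v(s,\pi)=a_v(s)\,\omega_\pi(\epsilon)\,\gamma_v(s,\pi)
\end{equation}
(Theorem \ref{thm:main}). Here $\omega_\pi$ is the central character and $\epsilon$ is one fixed central element of $G(k)$. The functions $a_v$ do not depend on $\pi$, they equal $1$ wherever the unramified computation holds, and their product is $1$. Multiplicativity follows from \eqref{eq:intro}. No multiplicity one theorem for the integral and no stability of $\gamma$-factors is used.

Behind \eqref{eq:intro} is a rigidity theorem (Theorem \ref{thm:rigid}). Local factors which vary meromorphically with the inducing parameters, are trivial on unramified representations, and have product $1$ on generic cusp forms, must be of the form $a_v(s)\omega_\pi(\epsilon)$. The known characterizations of $\gamma$-factors, such as \cite[Theorem 3.5]{Sh90} and \cite{HL}, include multiplicativity among their axioms, and this one does not. The point is that a meromorphic family which is known on unramified representations is known on all those with an Iwahori fixed vector. We show that Iwahori level at one varying prime leaves enough cusp forms to approximate tempered representations at the other places.

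Globalization by Poincar\'e series goes back to Henniart, Vign\'eras and Shahidi \cite[Proposition 5.1]{Sh90}. Its formulation through weak containment is due to Burger--Sarnak \cite{BS} and Sakellaridis--Venkatesh \cite[\S16]{SV}, and its combination with analytic continuation is the strategy of \cite{BP}. What we add is the control of the auxiliary place, the treatment of the central character, and a proof by resolution of singularities that the local integrals always vary meromorphically. We do not treat non-split groups, or integrals involving theta series or covering groups.

Section 1 recalls the model case. The general integrals and our hypotheses are described in Section 2. Sections 3 and 4 establish meromorphic continuation in families, and Section 5 contains the globalization. The functional equation, rigidity and multiplicativity are proved in Section 6. The last two sections treat the exterior cube and spin integrals.

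\section{The case of $GL_n\times GL_{n-1}$}

Let $F$ be a $p$-adic field. Let $\pi$ and $\tau$ be irreducible generic representations of $GL_n(F)$ and $GL_{n-1}(F)$, and let $W$ and $W'$ be Whittaker functions for them with respect to inverse characters. The integral
\[
\Psi(s,W,W')=\int_{N_{n-1}(F)\backslash GL_{n-1}(F)}W\begin{pmatrix}h&\\&1\end{pmatrix}W'(h)|\det h|^{s-\frac12}\,dh
\]
converges for $\re s\gg0$. Put $\widetilde W(g)=W(w\,{}^tg^{-1})$, with $w$ the long Weyl element. By \cite{JPSS},
\begin{equation}\label{eq:jpss}
\Psi(1-s,\widetilde W,\widetilde W')=\omega_\tau(-1)^{n-1}\gamma(s,\pi\times\tau)\,\Psi(s,W,W').
\end{equation}

Two features of \eqref{eq:jpss} will persist. Each side is an integral of Whittaker functions over an algebraic variety, and the two sides converge in opposite half planes. Moreover their ratio differs from the $\gamma$-factor by the value of the central character of $\pi\otimes\tau$ at a rational point, here $(1,(-1)^{n-1})$.

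\section{The general case; families and Rankin--Selberg data}

Let $\bA$ be the adeles of $k$ and $\psi_0\neq1$ a character of $k\backslash\bA$. Let $G$ be a split connected reductive group over $k$, with its Chevalley model, a Borel subgroup $B=TN$ and center $Z$. We fix a generic character $\psi$ of $N(k)\backslash N(\bA)$. We denote by $S_0$ a finite set of places containing the archimedean ones, outside which $\psi_0$ and $\psi$ are unramified.

Let $F=k_v$. Representations are smooth, and of Casselman--Wallach type when $F$ is archimedean. Induction is normalized. A \emph{generic representation} is an irreducible one with a non-zero continuous $\psi$-Whittaker functional. Cuspidal representations are unitary, and are called generic if they are globally $\psi$-generic.

\subsection{Families}
Let $P=MU$ be a standard parabolic subgroup and $\bar P=M\bar U$ its opposite. Put $\fa=X^*(M)\otimes\bR$, and let $\chi_\lambda$ be the unramified character of $M(F)$ attached to $\lambda\in\fa_\bC$. Let $\sigma$ be a unitary supercuspidal representation of $M(F)$ with a non-zero Whittaker functional $\ell_\sigma$ for $\psi|N\cap M$. If $F$ is archimedean, we take instead $M=T$ and $\sigma$ a unitary character. The \emph{family} attached to $(M,\sigma)$ is
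\[
I(\lambda)=\Ind_{\bar P(F)}^{G(F)}(\sigma\otimes\chi_\lambda),\qquad\lambda\in\fa_\bC,
\]
realized on one space by restriction to a good maximal compact subgroup. The Jacquet integral
\begin{equation}\label{eq:jac}
\xi\longmapsto\int_{U(F)}\ell_\sigma(\xi_\lambda(u))\psi^{-1}(u)\,du
\end{equation}
converges absolutely for $\re\lambda$ far in a cone and is entire in $\lambda$. For every $\lambda$ it is non-zero and spans the Whittaker functionals on $I(\lambda)$ (\cite{CS}, \cite[Chapter 15]{Wa}). The corresponding Whittaker functions are of moderate growth, locally uniformly in $\lambda$ (cf. \cite[\S2]{BP}).

Let $\Omega$ be the set of $\lambda$ for which $I(\lambda)$ has a generic quotient $\pi(\lambda)$. For such $\lambda$, \eqref{eq:jac} factors through $\pi(\lambda)$. The set $\Omega$ is dense, since $I(\lambda)$ is irreducible for $\lambda$ in general position. By the theorems of Jacquet, Rodier and Casselman, every generic representation is some $\pi(\lambda)$.

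A meromorphic function on $\fa_\bC\times\bC$ is \emph{regular along} $\lambda$ if it is holomorphic at some point of $\{\lambda\}\times\bC$. It is then holomorphic at all points of this line outside a discrete set.

\begin{definition}
A \emph{system} is a collection of meromorphic functions $c_v(s,\pi)$ of $s$, indexed by the places $v$ and the classes of generic representations $\pi$ of $G(k_v)$. It is \emph{analytic} if for every $v$ and every family there is a meromorphic function $C(\lambda,s)$ which is regular along each $\lambda\in\Omega$ and equals $c_v(s,\pi(\lambda))$ there.
\end{definition}

By a \emph{Langlands--Shahidi system} we mean a finite product
\[
\gamma_v(s,\pi)=\prod_i\gamma(m_is+n_i,\pi,r_i,\psi_{0,v})^{e_i},\qquad m_i\in\bR^\times,\ n_i\in\bR,\ e_i\in\bZ,
\]
of the factors of \cite{Sh90}, among which we count Tate's factors of the central character. We recall their properties from \cite[Theorem 3.5]{Sh90} and \cite{Sh10}. They are the Artin factors for unramified representations and at archimedean places. For $\Pi$ generic cuspidal and unramified outside $S\supset S_0$,
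\begin{equation}\label{eq:LS}
L^S(s,\Pi,r)=\prod_{v\in S}\gamma(s,\Pi_v,r,\psi_{0,v})\cdot L^S(1-s,\Pi,\tilde r).
\end{equation}
Finally, if $\pi$ is the generic constituent of a representation induced from a generic representation $\sigma$ of a Levi subgroup $M$, then $\gamma_v(s,\pi)=\gamma_v(s,\sigma)$, where the right side is formed with the irreducible constituents of the $r_i|\hat M$. In a family, $\gamma_v(s,\pi(\lambda))$ is therefore a product of non-zero meromorphic functions of linear forms $m_is+\ell(\lambda)$. Hence both $\gamma_v$ and $\gamma_v^{-1}$ are analytic systems.

\subsection{Rankin--Selberg data}
Write $G=G_1\times G_2$. The cusp form on $G_1$ will be integrated against an Eisenstein series induced from the cusp form on $G_2$. The group $G_2$ is trivial when that series is degenerate. A \emph{Rankin--Selberg datum} consists of the following objects over $k$.
\begin{itemize}
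\item A split reductive group $H$, with opposite parabolic subgroups $Q^+$ and $Q^-$ whose common Levi subgroup is a product $L=L_0\times G_2$.
\item A homomorphism $j$ from $L$ to the center of $G_1$, and $\nu,\nu_0\in X^*(L)\otimes\bR$, with $\nu$ positive on the coroots of the unipotent radical of $Q^+$.
\item Smooth varieties $Y^\pm$, with top forms $\mu^\pm$ and morphisms $a^\pm,b^\pm,c^\pm$ from $Y^\pm$ to $G_1$, $H$ and $\bG_a$ respectively.
\end{itemize}
We allow $Q^\pm=H$, which is the case of Section 1.

Let $\pi=\pi_1\otimes\pi_2$ be a generic representation of $G(F)$, with Whittaker functionals $\ell_1$ and $\ell_2$. Let $\xi\in\pi_1$, and let $f$ be a standard section of
\[
\Ind_{Q^\pm(F)}^{H(F)}\bigl((\omega_{\pi_1}\circ j)\chi_{s\nu+\nu_0}\otimes\pi_2\bigr).
\]
This means that the restriction of $f_s$ to a maximal compact subgroup $K_H$ in good position is $K_H$-finite and independent of $s$. Define
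\begin{equation}\label{eq:Psi}
\Psi_v^\pm(s,\xi,f)=\int_{Y^\pm(F)}\ell_1\bigl(\pi_1(a^\pm(y))\xi\bigr)\,\ell_2\bigl(f_s(b^\pm(y))\bigr)\,\psi_0(c^\pm(y))\,dy,
\end{equation}
where $dy$ is a constant multiple of $|\mu^\pm|$. Unfolding usually produces integrals over unipotent groups and over a quotient of a reductive group by a split solvable subgroup. They are of the form \eqref{eq:Psi}, because such a quotient map has a rational section.

Let $M(s)$ be the standard intertwining operator from $Q^+$ to $Q^-$. Then $M(s)f$ is a finite combination of standard sections with meromorphic coefficients, and we put
\[
\Psi_v(s,\xi,f)=\Psi_v^+(s,\xi,f),\qquad\tPsi_v(s,\xi,f)=\Psi_v^-(s,\xi,M(s)f).
\]
Our hypotheses are as follows.
\begin{itemize}
\item[(R1)] For every $v$ and every generic $\pi$, the integrals $\Psi_v^\pm$ converge absolutely for $\pm\re s\gg0$, and $\Psi_v$ is not identically zero.
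\item[(R2)] Let $\Pi$ be generic cuspidal and unramified outside a finite set $S\supset S_0$. There is a non-zero meromorphic function $\Gamma^S(s,\Pi)$ such that, for all data,
\[
\prod_{v\in S}\tPsi_v(s,\xi_v,f_v)=\Gamma^S(s,\Pi)\prod_{v\in S}\Psi_v(s,\xi_v,f_v).
\]
\end{itemize}
The meromorphic continuation implicit in (R2) follows from (R1), by Proposition \ref{prop:fam}. Hypothesis (R2) records that the integral is Eulerian. Indeed, the global integral unfolds to $E^S(s)\prod_S\Psi_v$, where $E^S$ is the contribution of the unramified places. After the functional equation of the Eisenstein series it unfolds to $\widetilde E^S(s)\prod_S\tPsi_v$. Thus $\Gamma^S=E^S/\widetilde E^S$.

We say that the datum \emph{represents} a Langlands--Shahidi system $\gamma_v$ if the following also holds.
\begin{itemize}
\item[(R3)] For $v\notin S_0$ and unramified data, $\tPsi_v=\gamma_v(s,\pi)\Psi_v\neq0$. Moreover $\Gamma^S(s,\Pi)=\prod_{v\in S}\gamma_v(s,\Pi_v)$.
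\end{itemize}
In practice both statements are read off from the unramified computation, the second by means of \eqref{eq:LS}. See Section 7.

\section{Resolution of singularities and elementary integrals}

We need a form with oscillation of the theorem on complex powers of Atiyah, Bernstein--Gelfand and Igusa \cite{At,Ig}. The proof follows theirs.

A function $\varphi(x,z)$ on an $F$-manifold, with a parameter $z\in\bC^m$, will be called \emph{smooth} if it is holomorphic in $z$ and is $C^\infty$ in $(x,z)$, or, for $p$-adic $F$, locally constant in $x$ uniformly in $z$. Let $Y$ be a smooth irreducible variety over $F$.

\begin{definition}
A \emph{monomial function} on $Y(F)$ is one which is given, off a proper closed subvariety, by
\begin{equation}\label{eq:mon}
\varphi(p(y),z)\,\psi_0(c(y))\prod_i\eta_i(g_i(y))\,|g_i(y)|^{l_i(z)}.
\end{equation}
Here $p$ is a rational map to a smooth projective variety $X$, $\varphi$ is smooth on $X(F)$, $c$ and $g_i\neq0$ are rational functions, the $\eta_i$ are unitary characters, and the $l_i$ are affine. A function $\Phi(y,z)$ is \emph{elementary} if there are finitely many measurable functions $\rho_\alpha(y)\geq0$ with sum $1$ such that each $\rho_\alpha\Phi$ is monomial.
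\end{definition}

Products of elementary functions are elementary. For $Y$ closed in affine $d$-space, let $\|y\|$ be $\max(1,|y_1|,\dots,|y_d|)$ if $F$ is $p$-adic and $(1+\sum y_i\bar y_i)^{[F:\bR]/2}$ otherwise. A partition of unity on $\bP^d(F)$ subordinate to the standard charts shows that $\|y\|^{-t}$ is elementary.

\begin{lemma}\label{lem:elem}
Let $R$ be a connected split solvable subgroup of a reductive group $G'$. Let $\theta_z$ be a character of $R(F)$ of the form $\psi_0(c)\prod\eta_i(g_i)|g_i|^{l_i(z)}$, with homomorphisms $c:R\to\bG_a$ and $g_i:R\to\bG_m$. Let $\Phi$ be smooth on $G'(F)$, supported in a fixed compact set modulo $R(F)$, with $\Phi(rg,z)=\theta_z(r)\Phi(g,z)$. Then $\Phi(a(y),z)$ is elementary for every morphism $a:Y\to G'$.
\end{lemma}

\begin{proof}
The map $g\mapsto\bar g$ from $G'$ to $R\backslash G'$ has sections $e_\alpha$ over the members $X_\alpha$ of a finite Zariski open cover. Choose smooth $\rho_\alpha\geq0$, compactly supported in $X_\alpha(F)$, whose sum is at most $1$ and equals $1$ on the support of $\Phi$. Over $X_\alpha$ we have
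\[
\rho_\alpha(\bar g)\Phi(g,z)=\bigl[\rho_\alpha(\bar g)\Phi(e_\alpha(\bar g),z)\bigr]\,\theta_z\bigl(g\,e_\alpha(\bar g)^{-1}\bigr).
\]
The bracket extends by zero to a smooth projective completion of $X_\alpha$. If the image of $Y$ misses $X_\alpha$, the pull back of this term is zero. Otherwise the formula holds on a dense open subset of $Y$ and is of the form \eqref{eq:mon}.
\end{proof}

\begin{proposition}\label{prop:res}
Let $\Phi$ be elementary and let $\mu$ be a rational top form on $Y$. Suppose that $\int_{Y(F)}\Phi(y,z)|\mu|$ converges absolutely for $z$ in a non-empty open set $D$. Then there is a meromorphic function on $\bC^m$, holomorphic outside a locally finite union of affine hyperplanes, which agrees with the integral on $D$ outside these hyperplanes.
\end{proposition}

\begin{proof}
We may assume that $\Phi$ is monomial. By Hironaka's theorem we may also assume that $Y$ is projective, that $p$ and $c:Y\to\bP^1$ are morphisms, and that the divisors of $\mu$ and the $g_i$ and the poles of $c$ lie in a divisor with strict normal crossings. A partition of unity on the compact manifold $Y(F)$ reduces us to the value at $w_j=m_j(z)$, with $m_j$ affine, of
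\[
J(z,w)=\int_{F^n}\varphi(x,z)\,\psi_0(ux^{-e})\prod_j\eta_j(x_j)|x_j|^{w_j}\,dx.
\]
Here $\varphi$ is smooth with compact support, $e\in\bZ_{\geq0}^n$, and $u$ is a unit. Where $c$ has no pole we have absorbed $\psi_0(c)$ in $\varphi$, so that $e=0$ and $u$ is constant. If $e\ne0$, say $e_1>0$, we make $u$ constant by absorbing an $e_1$-th root of $u/u(0)$ in $x_1$.

The function $J$ is holomorphic where all $\re w_j>-1$. We claim that it continues meromorphically, with poles only on a locally finite family of hyperplanes $w_j=\text{const}$. For $e=0$ this is Tate's local theory in each variable.

Suppose $e_1>0$ and $F$ is archimedean. Then $\psi_0(ux^{-e})$ is a constant multiple of $x^ex_1\partial_1\psi_0(ux^{-e})$, where $\partial_1$ is the holomorphic derivative if $F=\bC$. Integration by parts gives an integral of the same kind, in which $w_j$ has increased by a fixed amount whenever $e_j>0$. This can be repeated indefinitely. The other variables do not occur in the phase and are treated as before.

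Suppose $e_1>0$ and $F$ is $p$-adic. Let $V$ be an open subgroup of the units such that $x_1\mapsto vx_1$, $v\in V$, preserves $\varphi$ and $\eta_1$. We have $\int_V\psi_0(bv^{-e_1})\,dv=0$ for $|b|$ large. Hence the region where $|x^e|$ is small contributes nothing. On its complement the phase is locally constant and can be absorbed in $\varphi$. The claim follows.

For $z\in D$, the integral $J(z,w)$ converges and is continuous on the closed region $\re w_j\geq\re m_j(z)$. So if $m_j$ is constant, $J$ has no pole along $w_j=m_j$. Thus $J(z,m(z))$ is well defined, and it is the required function.
\end{proof}

\section{Integration in families}

Fix a family $I(\lambda)=I_1(\lambda)\otimes I_2(\lambda)$ for $G_1\times G_2$. We form \eqref{eq:Psi} with $I(\lambda)$ and its Jacquet integral in place of $\pi$, taking $\xi$ and $f$ independent of $\lambda$ on the maximal compact subgroups. For $\lambda\in\Omega$ this gives exactly the local integrals of $\pi(\lambda)$.

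\begin{proposition}\label{prop:fam}
Assume the convergence in {\rm(R1)}. There are meromorphic functions $\Psi(\lambda,s)$ and $\tPsi(\lambda,s)$ on $\fa_\bC\times\bC$, regular along every $\lambda$, which for $\lambda\in\Omega$ continue the integrals $\Psi_v(s,\xi,f)$ and $\tPsi_v(s,\xi,f)$ of $\pi(\lambda)$.
\end{proposition}

\begin{proof}
The coefficients of $M(s)f$ are meromorphic in $(\lambda,s)$, and holomorphic when $\re s$ is large in terms of $\lambda$. They are thus regular along every $\lambda$. It is therefore enough to treat $\Psi^\pm$, and by symmetry $\Psi^+$. We drop the sign. We may assume that $Y$ is irreducible and affine.

Let $\Psi(\lambda,s,t)$ be the integral with the factor $\|y\|^{-t}$ inserted. By moderate growth it is holomorphic on a connected open set
\[
D=\{\re t>T(\lambda,s)\},
\]
with $T$ continuous. Put $\Phi_1(g)=\ell_{\sigma_1}(\xi_\lambda(g))$ and $\Phi_2(h)=\ell_{\sigma_2}(f_{\lambda,s}(h)(1))$. When the Jacquet integral converges,
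\begin{equation}\label{eq:double}
\Psi(\lambda,s,t)=\int\Phi_1(u_1a(y))\,\Phi_2(u_2b(y))\,\psi^{-1}(u_1u_2)\,\psi_0(c(y))\,\|y\|^{-t}\,du_1\,du_2\,dy,
\end{equation}
the integral being over the $F$-points of $U_1\times U_2\times Y$.

The Whittaker functions of $\sigma$ are bounded, and compactly supported modulo $N\cap M$ and the center of $M$. Hence each $|\Phi_i|$ is bounded by a multiple of a spherical section. The integral of the absolute value over $U_1\times U_2$ is then at most a constant times a power of $\|y\|$. So \eqref{eq:double} converges absolutely on a non-empty open subset of $D$.

Lemma \ref{lem:elem} applies to $\Phi_1$, with $R_1$ the product of $\bar U_1$, $N\cap M_1$ and the connected center of $M_1$. It applies to $\Phi_2$, with the product of the analogous group $R_2$, a Borel subgroup of $L_0$ and the unipotent radical of $Q$. By Proposition \ref{prop:res}, $\Psi(\lambda,s,t)$ continues meromorphically, with poles on a locally finite union of hyperplanes.

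We claim that no polar hyperplane contains a line $\{\lambda_0\}\times\bC\times\{0\}$. The equation of such a hyperplane does not involve $s$. It must involve $t$, since the hyperplane misses $D$. It is therefore $t=t(\lambda)$, with $t(\lambda)$ affine and $t(\lambda_0)=0$. Then $\re t(\lambda)\geq0$ on a non-empty open set $V$. For $(\lambda,s)$ outside a proper analytic subset $A$, we have $|\Psi(\lambda,s,t)|\to\infty$ as $t\to t(\lambda)$. On the other hand, let $\lambda\in V\cap\Omega$ and $\re s\gg0$. By (R1), and since $\|y\|\geq1$, the function $t\mapsto\Psi(\lambda,s,t)$ is holomorphic and bounded for $\re t>0$. Thus $A$ contains a half plane in $\{\lambda\}\times\bC$, and so the whole line. As $\Omega$ is dense, $A$ contains $V\times\bC$. This contradiction proves the claim.

It follows that $\Psi(\lambda,s)=\Psi(\lambda,s,0)$ is defined and regular along every $\lambda$. For $\lambda\in\Omega$ and $\re s\gg0$ it equals the original integral, by dominated convergence as $t\downarrow0$.
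\end{proof}

\section{Cusp forms of Iwahori level}

\subsection{Regular representations}
We call a generic representation of $G(F)$ \emph{regular} if it is an irreducible member $I(\lambda)$ of a family with $\lambda\in i\fa$. If $F$ is archimedean we also require that its infinitesimal character take no real value on a coroot. Unitary generic supercuspidal representations are regular.

We use two irreducibility criteria. For $p$-adic $F$ and $\lambda\in i\fa$, $I(\lambda)$ is irreducible when $\sigma\otimes\chi_\lambda$ has trivial stabilizer in $N_G(M)/M$ (Bruhat). For archimedean $F$, a principal series is irreducible when its infinitesimal character takes no real value on a coroot (cf. \cite{SpV}). Thus the regular parameters are dense in $i\fa$. Since $i\fa$ is a real form of $\fa_\bC$, \emph{a meromorphic function of $(\lambda,s)$ which is regular along these parameters and vanishes there is zero.}

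\begin{lemma}\label{lem:supply}
Every unitary character $\omega$ of $Z(F)$ is the central character of a regular principal series, which may be taken unramified if $F$ is $p$-adic and $\omega$ is unramified. If $\omega$ is unramified and the residue field is large, it is also the central character of a generic supercuspidal representation.
\end{lemma}

\begin{proof}
Extend $\omega$ to a unitary character of $T(F)$, unramified if $\omega$ is. Twist it by $\chi_\lambda$, with $\lambda$ imaginary and in general position in the span of the roots. This gives the first assertion.

For the second, take an elliptic maximal torus over the residue field and a character of it in general position, trivial on the center. The corresponding Deligne--Lusztig representation is irreducible, cuspidal and generic \cite{DL}. Inflate it to $G(\sO_F)$, extend it by $\omega$ to $Z(F)G(\sO_F)$, and induce compactly. The result is supercuspidal and has a Whittaker functional for some generic character. The $F$-points of the adjoint torus permute the generic characters transitively, so a conjugate of it is $\psi$-generic.
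\end{proof}

For weak containment, the Fell topology and the continuity of induction we refer to \cite[Appendix F]{BHV} and \cite{Di}. Let $L^2(\omega,\psi)$ be the unitary representation of $G(F)$ induced from the character $\omega\psi$ of $Z(F)N(F)$.

\begin{lemma}\label{lem:weak}
A regular representation with central character $\omega$ is weakly contained in $L^2(\omega,\psi)$.
\end{lemma}

\begin{proof}
Absorb $\chi_\lambda$ in $\sigma$. The representation is irreducible, so it is also induced from $P$. Let $\psi_M$ be the character of $N$ equal to $\psi$ on $N_M=N\cap M$ and trivial on $U$. It is a limit of conjugates of $\psi$ by the center $Z_M$ of $M$. By continuity of induction,
\[
\Ind_{ZN}^G(\omega\psi_M)=\Ind_P^G\Ind_{ZN_M}^M(\omega\psi)
\]
is weakly contained in $L^2(\omega,\psi)$. Now $\sigma$ embeds in $\Ind_{Z_MN_M}^M(\omega_\sigma\psi)$ by its Whittaker model, and $\omega_\sigma$ is weakly contained in $\Ind_Z^{Z_M}\omega$. Thus $\sigma$ is weakly contained in $\Ind_{ZN_M}^M(\omega\psi)$, and the lemma follows.
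\end{proof}

We say that $\pi_j$ tends to $\pi$ \emph{in a family} if, for some family, $\pi_j\cong I(\lambda_j)$ and $\pi\cong I(\lambda)$ with $\lambda_j\to\lambda$.

\begin{lemma}\label{lem:fell}
Let $\pi$ be regular. If irreducible unitary representations $\pi_j$ tend to $\pi$ in the Fell topology, then a subsequence tends to $\pi$ in a family.
\end{lemma}

\begin{proof}
Let $F$ be $p$-adic and $\pi=I(\lambda)$. The cuspidal support is continuous on the unitary dual \cite{Ta}. So for large $j$, $\pi_j$ is a subquotient of some $I(\lambda_j)$ with $\lambda_j\to\lambda$. Irreducibility is an open condition on $\lambda$, and we are done.

Let $F$ be archimedean. The infinitesimal character is continuous on the unitary dual \cite{BD}. By the criterion above, $\pi_j$ is for large $j$ a full principal series $\Ind\chi_j$. The differentials of the $\chi_j$ are bounded, so we may assume $\chi_j\to\chi$. The representation $\Ind\chi$ has the infinitesimal character of $\pi$, hence is irreducible. Suppose it is not isomorphic to $\pi$. By the density theorem there is $h\in C_c^\infty(G(F))$, finite on both sides under a maximal compact subgroup, with $(\Ind\chi)(h)=0$ and $\pi(h)\neq0$. Then
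\[
\|\pi_j(h)\|^2\leq\tr(\Ind\chi_j)(h^**h)\longrightarrow\tr(\Ind\chi)(h^**h)=0.
\]
This contradicts the lower semicontinuity of $\pi\mapsto\|\pi(h)\|$ \cite[3.3.2]{Di}.
\end{proof}

\subsection{Globalization}

\begin{theorem}\label{thm:glob}
Let $S\supset S_0$ be finite, and let $\omega$ be a unitary character of $Z(k)\backslash Z(\bA)$ unramified outside $S$. For $v\in S$ let $\pi_v$ be regular with central character $\omega_v$. Assume that $\pi_u$ is supercuspidal for some finite $u\in S$. Then there are generic cuspidal representations $\Pi^j$ and places $w_j\notin S$ such that
\begin{enumerate}
\item $\Pi^j$ is unramified outside $S\cup\{w_j\}$ and has an Iwahori fixed vector at $w_j$;
\item for each $v\in S$, $\Pi^j_v$ tends to $\pi_v$ in a family.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the set of the $G(k_S)$-components of the generic cuspidal representations which satisfy (1) for some place. We show that
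\[
\mathcal R=\pi_u\otimes\bigotimes_{v\in S,\,v\neq u}L^2(\omega_v,\psi_v)
\]
is weakly contained in $\mathcal A$. Realize $\pi_u$ in its Whittaker model. Let $\phi_S\neq0$ be a vector of $\mathcal R$ which is a smooth function, compactly supported modulo $ZN$. Such vectors are dense. Let $E\subset G(k_S)$ be a compact set containing $1$.

Choose $w\notin S$. Let $K_w$ be the Iwahori subgroup which reduces to $B$, and let $K_v=G(\sO_v)$ for the other $v\notin S$. For $v\notin S$ let $\phi_v$ be supported on $Z(k_v)N(k_v)K_v$, with $\phi_v(zn\kappa)=\omega_v(z)\psi_v(n)$. Put $\phi=\phi_S\prod_{v\notin S}\phi_v$ and
\[
\mathcal P(g)=\sum_{\gamma\in Z(k)N(k)\backslash G(k)}\phi(\gamma g).
\]
By strong approximation, $N(\bA)=N(k)\bigl(C\times\prod_{v\notin S}N(\sO_v)\bigr)$ with $C\subset N(k_S)$ compact. Since $N(\sO_w)\subset K_w$, the support of $\phi$ lies in $Z(\bA)N(k)D$, where
\[
D=D_S\times\prod_{v\notin S}K_v
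\]
and $D_S$ is compact and \emph{independent of $w$}. In particular the sum is locally finite, and $\mathcal P$ has compact support modulo $Z(\bA)G(k)$.

The function $\mathcal P$ is cuspidal, because it generates a supercuspidal representation of $G(k_u)$. Let $\mathcal P'\neq0$ be its projection to an irreducible cuspidal subspace. Then $\mathcal P'$ is fixed by $\prod_{v\notin S}K_v$. Unfolding $\langle\mathcal P',\mathcal P\rangle\neq0$ shows that $\mathcal P'$ has a non-zero Whittaker coefficient. So the $G(k_S)$-component of that subspace belongs to $\mathcal A$.

Let $g\in D$ and $h\in E$, and suppose $\phi(\gamma gh)\neq0$. After changing $\gamma$ by $N(k)$, we have $\gamma\in Z(\bA)DE^{-1}D^{-1}$. The image of $\gamma$ in the adjoint group is a rational point in a compact adelic set which does not depend on $w$. Hence the point $\gamma B$ lies in a finite subset of $(G/B)(k)$ which does not depend on $w$. Moreover $\gamma\in Z(k_w)K_w$, so $\gamma B$ is congruent to $B$ modulo $w$. For all but finitely many $w$ this forces $\gamma\in B(k)$. Fix such a $w$. For $g$ in the support of $\phi$ and $h\in E$ we obtain
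\[
\mathcal P(gh)=\sum_{t\in Z(k)\backslash T(k)}\phi(tgh).
\]
Now
\[
\langle h\mathcal P,\mathcal P\rangle=\int_{Z(\bA)N(k)\backslash G(\bA)}\mathcal P(gh)\overline{\phi(g)}\,dg.
\]
Since $\psi$ is generic, integration over $N(k)\backslash N(\bA)$ kills the terms with $t\notin Z(k)$. Therefore $\mathcal P\neq0$ and
\[
\frac{\langle h\mathcal P,\mathcal P\rangle}{\langle\mathcal P,\mathcal P\rangle}=\frac{\langle h\phi_S,\phi_S\rangle}{\langle\phi_S,\phi_S\rangle},\qquad h\in E.
\]
As $E$ and $\phi_S$ were arbitrary, $\mathcal R$ is weakly contained in $\mathcal A$.

By Lemma \ref{lem:weak}, $\bigotimes_{v\in S}\pi_v$ lies in the closure of $\mathcal A$. The unitary dual is second countable, so it is the limit of a sequence $\Pi^j_S$ in $\mathcal A$. Then $\Pi_v^j\to\pi_v$ for each $v\in S$, and Lemma \ref{lem:fell} completes the proof.
\end{proof}

\begin{remark}\label{rem:complete}
Any regular $\pi$ at any place $v$ is part of a collection as in the theorem, with $u\neq v$. Indeed $Z$ is a product of groups $\bG_m$ and $\mu_n$, so $Z(k_v)$ embeds as a closed subgroup of $Z(k)\backslash Z(\bA)$, and $\omega_\pi$ extends to some $\omega$. Lemma \ref{lem:supply} provides the other components. They can be chosen to depend only on $\omega_\pi$.
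\end{remark}

\section{Multiplicativity}

\subsection{The local functional equation}
Our first result does not require the $L$-function to be of Langlands--Shahidi type.

\begin{theorem}\label{thm:FE}
Assume {\rm(R1)} and {\rm(R2)}. There is a unique system $\Gamma_v$ such that
\[
\tPsi_v(s,\xi,f)=\Gamma_v(s,\pi)\,\Psi_v(s,\xi,f)
\]
for every place $v$, every generic $\pi$ and all data. It is analytic, and $\Gamma^S(s,\Pi)=\prod_{v\in S}\Gamma_v(s,\Pi_v)$.
\end{theorem}

\begin{proof}
Consider the following property of $\pi$: for any two data $d=(\xi,f)$ and $d'=(\xi',f')$,
\begin{equation}\label{eq:det}
\tPsi_v(s,d)\Psi_v(s,d')-\tPsi_v(s,d')\Psi_v(s,d)=0.
\end{equation}
Suppose first that $\pi$ is a component of a generic cuspidal representation. In (R2), with $v\in S$, choose data for which the right side is non-zero. Then all factors on both sides are non-zero. Varying the data at $v$ alone gives \eqref{eq:det}.

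In a family, the left side of \eqref{eq:det} is meromorphic in $(\lambda,s)$ and regular along every $\lambda$, by Proposition \ref{prop:fam}. So the property passes to limits in a family. By Theorem \ref{thm:glob} and Remark \ref{rem:complete} it holds for all regular $\pi$. It therefore holds identically in every family.

Thus $\tPsi(\lambda,s)/\Psi(\lambda,s)$ is the same for all data with $\Psi\ne0$. Given $\lambda\in\Omega$, (R1) allows us to choose the data with $\Psi(\lambda,\cdot)\neq0$. Hence this quotient is regular along $\lambda$, and it defines $\Gamma_v(s,\pi(\lambda))$. The last assertion follows from (R2).
\end{proof}

\subsection{Rigidity}
We begin with an elementary fact.

\begin{lemma}\label{lem:per}
For $p$ in a finite set of primes, let $F_p$ be a meromorphic function on $\bC$ with period $\tau_p=2\pi i/\log p$. If $\prod_pF_p=1$, then each $F_p$ is constant.
\end{lemma}

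\begin{proof}
Put $\Delta_lh(z)=h(z+\tau_l)-h(z)$. Suppose that $h$ has period $\tau_p$ and that $\Delta_lh$ is constant for some $l\neq p$. Then $h'$ has two periods with real irrational ratio, so it is constant. Being periodic, $h$ is constant too. Now $F_p'/F_p$ is killed by $\prod_{l\neq p}\Delta_l$, so it is constant by induction. Thus $F_p(z)=b_pp^{m_pz}$ with $m_p\in\bZ$, and unique factorization gives $m_p=0$.
\end{proof}

\begin{theorem}\label{thm:rigid}
Let $c_v$ be an analytic system. Assume that $c_v(s,\pi)=1$ when $v\notin S_0$ and $\pi$ is unramified, and that $\prod_vc_v(s,\Pi_v)=1$ for every generic cuspidal $\Pi$. Then there are $\epsilon\in Z(k)$ and meromorphic functions $a_v$ such that
\[
c_v(s,\pi)=a_v(s)\,\omega_\pi(\epsilon)
\]
for all $v$ and all generic $\pi$. For $v\notin S_0$ we have $a_v=1$ and $\epsilon\in Z(\sO_v)$. Moreover $\prod_va_v=1$.
\end{theorem}

\begin{proof}
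\emph{Reduction to the center.} Let $v\notin S_0$. On the family of unramified principal series, $C(\lambda,s)=1$ whenever $I(\lambda)$ is irreducible, and hence identically. Every irreducible representation with an Iwahori fixed vector is a quotient of a member of this family \cite{Ca}. So $c_v=1$ on all generic representations with an Iwahori fixed vector.

For the representations of Theorem \ref{thm:glob} we therefore have $\prod_{v\in S}c_v(s,\Pi^j_v)=1$. Passing to the limit, for $s$ outside a discrete set,
\begin{equation}\label{eq:limit}
\prod_{v\in S}c_v(s,\pi_v)=1.
\end{equation}
By Remark \ref{rem:complete}, for regular $\pi$ the function $c_v(s,\pi)$ is non-zero and depends only on $\omega_\pi$. We denote it by $c_v(\omega_\pi)$, suppressing $s$. By Lemma \ref{lem:supply}, $c_v(\omega)$ is defined for all unitary $\omega$, and equals $1$ if $v\notin S_0$ and $\omega$ is unramified. Now \eqref{eq:limit} gives
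\begin{equation}\label{eq:prod}
\prod_vc_v(\omega_v)=1
\end{equation}
for every unitary character $\omega$ of $Z(k)\backslash Z(\bA)$.

The identity component of the dual of $Z(k_v)$ consists of the restrictions of the $\chi_\lambda$ with $\lambda\in iX^*(G)_\bR$. Twisting by these preserves regularity. Hence $c_v(\omega\chi_\lambda)$ extends to a meromorphic function of $(\lambda,s)$, regular along each imaginary $\lambda$. In particular, if $\omega_j\to\omega$, then $c_v(\omega_j)\to c_v(\omega)$ for $s$ outside a discrete set.

\emph{Unramified twists.} Choose a finite $S\supset S_0$ with $Z(\bA)=Z(k)Z(k_S)\prod_{v\notin S}Z(\sO_v)$. Let $\Lambda=Z(\sO_S)$, a finitely generated discrete subgroup of $Z(k_S)$. A unitary character of $Z(k)\backslash Z(\bA)$ is the same as a pair $(\omega_S,\eta)$ of unitary characters of $Z(k_S)$ and $\prod_{v\notin S}Z(\sO_v)$ such that $\omega_S\eta=1$ on $\Lambda$. We use the following form of Chevalley's theorem \cite{Ch}: every character of $\Lambda$ of finite order is the restriction of some $\eta$, which can be chosen trivial at any given finite set of places. For the factors $\mu_n$ of $Z$ this is obvious.

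Let $v\notin S$ have residue characteristic $p$, and let $\eta_v$ be a character of $Z(\sO_v)$. Choose $\eta'$, supported on a finite set $\Sigma$ of places not dividing $p$, with $\eta_v\eta'=1$ on $\Lambda$. Let $\omega$ correspond to $(1,\eta_v\eta')$. The global characters $\omega\chi_\lambda$ and $\chi_\lambda$ have the same components in $S$. Dividing their equations \eqref{eq:prod}, we get
\[
c_v(\omega_v\chi_\lambda)\prod_{w\in\Sigma}c_w(\omega_w\chi_\lambda)=1,
\]
first for imaginary $\lambda$ and then identically. Fix $\lambda_0$ and $s$ in general position and $\beta\in X^*(G)$, and put $\lambda=\lambda_0+z\beta$. Group the factors according to residue characteristic and apply Lemma \ref{lem:per}. We find that $c_v(\omega_v\chi_\lambda)$ does not depend on $\lambda$. Thus for $v\notin S$, $c_v(\omega)$ depends only on $\omega|Z(\sO_v)$.

\emph{Construction of $\epsilon$.} We may now put $e(\eta)=\prod_{v\notin S}c_v(\eta_v)$. Writing $c_S=\prod_{v\in S}c_v$, equation \eqref{eq:prod} reads
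\[
c_S(\omega_S)\,e(\eta)=1\qquad\text{if }\omega_S\eta=1\text{ on }\Lambda.
\]
Every unitary character of $\Lambda$ extends to $Z(k_S)$, so $e(\eta)$ depends only on $\eta|\Lambda$. By Chevalley's theorem, any two characters of $\Lambda$ of finite order come from characters $\eta$ and $\eta'$ with disjoint supports, and then $e(\eta\eta')=e(\eta)e(\eta')$. So $e$ is a homomorphism on the torsion subgroup of the dual group $\hat\Lambda$. Its values are roots of unity, independent of $s$. Moreover
\begin{equation}\label{eq:cS}
c_S(\omega_S)=e(\omega_S|\Lambda)
\end{equation}
whenever $\omega_S|\Lambda$ has finite order.

Restriction from the dual of $Z(k_S)$ to $\hat\Lambda$ is an open map. Hence a sequence of torsion points tending to $1$ in $\hat\Lambda$ lifts to a sequence tending to $1$, and \eqref{eq:cS} shows that $e$ is continuous. The torsion subgroup is dense in $\hat\Lambda$, so $e$ extends to a continuous character of $\hat\Lambda$. By duality, $e(\theta)=\theta(\epsilon)$ for some $\epsilon\in\Lambda$.

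This gives $c_v(\omega)=\omega(\epsilon)$ for $v\notin S$. It gives $c_S(\omega_S)=\omega_S(\epsilon)$ for a dense set of $\omega_S$, and so for all. Varying one component of $\omega_S$, we obtain $c_v(\omega)=a_v(s)\omega(\epsilon)$ for every $v$, with $a_v=c_v(1)$ and $\prod_va_v=1$.

The formula of the theorem now holds for regular $\pi$. Since the system is analytic, it holds for all generic $\pi$. For $v\notin S_0$ we have $a_v(s)\omega(\epsilon)=1$ for all unramified $\omega$, whence $a_v=1$ and $\epsilon\in Z(\sO_v)$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let a Rankin--Selberg datum satisfy {\rm(R1)} and {\rm(R2)} and represent the Langlands--Shahidi system $\gamma_v$. There are $\epsilon\in Z(k)$, integral outside $S_0$, and meromorphic functions $a_v$, equal to $1$ outside $S_0$ and with product $1$, such that
\begin{equation}\label{eq:main}
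\tPsi_v(s,\xi,f)=a_v(s)\,\omega_\pi(\epsilon)\,\gamma_v(s,\pi)\,\Psi_v(s,\xi,f)
\end{equation}
for every place $v$, every generic representation $\pi$ of $G(k_v)$ and all data.

In particular, if $\pi$ is the generic constituent of a representation parabolically induced from a generic representation $\sigma$, then
\[
\Gamma_v(s,\pi)=a_v(s)\,\omega_\sigma(\epsilon)\,\gamma_v(s,\sigma).
\]
At an archimedean place, \eqref{eq:main} holds with the Artin factors of $\pi$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:FE} and Section 2.1, $c_v=\Gamma_v/\gamma_v$ is an analytic system. By (R3) it satisfies the hypotheses of Theorem \ref{thm:rigid}, which gives \eqref{eq:main}. The other assertions follow from the properties of $\gamma_v$.
\end{proof}

\begin{remark}\label{rem:a}
Every system $a_v(s)\omega_\pi(\epsilon)$ as in Theorem \ref{thm:rigid} satisfies its hypotheses, so that theorem cannot be improved. There are two useful special cases. If $k=\bQ$ and $S_0=\{\infty\}$, then all $a_v=1$ and $\epsilon^2=1$. Secondly, suppose that for some $\beta\in X^*(G)_\bR$, twisting $\pi$ by $\chi_{z\beta}$ replaces $s$ by $s+z$ in both $\Gamma_v$ and $\gamma_v$. Then $a_v(s+z)=a_v(s)\chi_{z\beta}(\epsilon)$, so $a_v(s)$ is a non-zero constant times $\chi_{s\beta}(\epsilon)$.
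\end{remark}

\section{Example: The case of the exterior cube for $GL_6$}

Take $G=G_1=GL_6\times GL_1$ and write its representations as $\pi\otimes\chi$. Put $\eta=\omega_\pi\chi^2$. Let $H=GSp_6$ and let $Q^+$ be the Siegel parabolic subgroup, with the character
\[
\mathrm{diag}(\alpha g,g^*)\longmapsto\omega_\pi(\alpha\det g)\,\bigl(\chi|\cdot|^{s-\frac12}\bigr)\bigl(\alpha^3(\det g)^2\bigr),\qquad\alpha\in GL_1,\ g\in GL_3.
\]
Ginzburg and Rallis \cite{GR} integrate a cusp form on $GL_6$ against the corresponding Eisenstein series over $GSp_6$ modulo its center. We use the following results of their paper, in which our $s$ is written $2s-\frac12$.

The integral unfolds to an Euler product. The local integrand is a translate of a Whittaker function times the section. It is integrated over a unipotent group and over the quotient of $GSp_6$ by its center and a unipotent subgroup, so the local integral is of the form \eqref{eq:Psi}. At every place it converges absolutely for $\re s\gg0$ and is not identically zero. For unramified data it equals
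\[
\frac{L(s,\pi,\wedge^3\otimes\chi)}{b(s,\eta)},\qquad b(s,\eta)=L(2s+1,\eta)L(4s,\eta^2).
\]

Conjugating $Q^-$ to $Q^+$ identifies $\Psi^-$ with the same integral for $\omega_\pi^{-1}\chi^{-1}$ at $1-s$. This gives (R1) and (R2). By the Gindikin--Karpelevich formula, $M(s)$ acts on the spherical section by $L(2s-2,\eta)L(4s-3,\eta^2)/b(s,\eta)$. The dual of $\wedge^3$ is $\wedge^3\otimes\det^{-1}$. Hence for unramified data
\[
\frac{\tPsi_v}{\Psi_v}=\frac{L(1-s,\tilde\pi,\wedge^3\otimes\chi^{-1})}{L(s,\pi,\wedge^3\otimes\chi)}\cdot\frac{L(2s-2,\eta)\,L(4s-3,\eta^2)}{L(3-2s,\eta^{-1})\,L(4-4s,\eta^{-2})}.
\]
The function $1/\Gamma^S$ is the same expression in partial $L$-functions. The twisted exterior cube is the Langlands--Shahidi $L$-function of the Levi subgroup of type $A_5$ in $E_6$. Thus \eqref{eq:LS} gives (R3). Everything depends on $(\chi,s)$ only through $\chi|\cdot|^s$, so Theorem \ref{thm:main} and Remark \ref{rem:a} yield the following.

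\begin{theorem}
There are $S_0$-units $\epsilon_1,\epsilon_2$ and constants $a_v\in\bC^\times$, equal to $1$ outside $S_0$ and with product $1$, with the following property. For every place $v$, every generic $\pi$ and every $\chi$, the Ginzburg--Rallis integral satisfies a local functional equation with factor
\[
a_v\,\omega_\pi(\epsilon_1)\,\chi(\epsilon_2)|\epsilon_2|_v^s\,\frac{\gamma(s,\pi,\wedge^3\otimes\chi,\psi_{0,v})}{\gamma(2s-2,\eta,\psi_{0,v})\,\gamma(4s-3,\eta^2,\psi_{0,v})}.
\]
\end{theorem}

The denominator is the usual normalizing factor of the intertwining operator.

\section{The case of the spin $L$-function for $GSp_6$}

For simplicity we take the central character to be trivial, so that $G=G_1=PGSp_6$. Let $H=PGL_2$, with the character $\mathrm{diag}(a,1)\mapsto|a|^{s-\frac12}$ of its Borel subgroup. Bump and Ginzburg \cite{BG} integrate a Fourier coefficient of the cusp form against the Eisenstein series on $H$. They show that the integral unfolds to the Whittaker model, with local integrals taken over a unipotent group and over $H$ modulo its maximal unipotent subgroup. For unramified data the value is $L(s,\pi,\mathrm{spin})/\zeta_v(2s)$. Convergence and non-vanishing at all places are proved by Vo \cite{Vo}.

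Here $\Psi^-$ is the same integral at $1-s$, and $M(s)$ acts on the spherical section by $\zeta_v(2s-1)/\zeta_v(2s)$. The spin $L$-function is the Langlands--Shahidi $L$-function of the Levi subgroup of type $C_3$ in $F_4$. Hypotheses (R1)--(R3) follow as in Section 7, and we obtain the following.

\begin{theorem}
For every place $v$ and every generic representation $\pi$ of $PGSp_6(k_v)$, the Bump--Ginzburg integral satisfies a local functional equation with factor
\[
a_v(s)\,\frac{\gamma(s,\pi,\mathrm{spin},\psi_{0,v})}{\gamma(2s-1,1,\psi_{0,v})}.
\]
The functions $a_v$ are independent of $\pi$, equal $1$ outside $S_0$, and have product $1$.
\end{theorem}

\end{document}
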